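\documentclass[10pt,leqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\l{\lambda}
\def\Rm{\operatorname{Rm}}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}

\title[]{K\"ahler rigidity and the Miyaoka-Yau inequality for negative Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed oriented Einstein four-manifold with scalar curvature $S<0$ and $\det W^+\leq 0$ satisfies $\int|W^+|^2\leq\int S^2/24$, with equality exactly when it is K\"ahler up to a double cover. Consequently $\chi\geq3\tau$, with equality only for complex hyperbolic manifolds. If the middle eigenvalue of $W^+$ is at least $-\frac{S}{16}$, then the manifold or a double cover is a minimal symplectic manifold of general type. The integral inequality extends to metrics with $\delta W^+=0$.
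\end{abstract}

\maketitle

\section{Introduction}

This paper addresses the following question.
\begin{question}\label{question}
Let $(M^4,g)$ be a closed Einstein manifold with negative scalar curvature. How much of K\"ahler geometry is forced by an open condition on its self-dual Weyl tensor?
\end{question}

We first fix the notation. Manifolds are connected. On an oriented Riemannian four-manifold we regard the self-dual Weyl tensor $W^+$ as a trace-free symmetric endomorphism of the bundle $\Lambda^+$ of self-dual two-forms. Its eigenvalues are $\l_1\leq\l_2\leq\l_3$, and $|W^+|^2=\l_1^2+\l_2^2+\l_3^2$. If $g$ is Einstein with scalar curvature $S$, the curvature operator $\Rm$ acts on $\Lambda^+$ by $\Rm^+=W^++\frac S{12}I$. On a K\"ahler surface the eigenvalues of $W^+$ are $\frac S6,-\frac S{12},-\frac S{12}$, so $|W^+|^2=\frac{S^2}{24}$ and $\det W^+$ has the sign of $S$. Note that
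\[
\det W^+\leq0\quad\Longleftrightarrow\quad\l_2\geq0 .
\]

The corresponding question for $S>0$ is well understood. Building on Derdzinski's work \cite{Der83}, Wu \cite{Wu21} and LeBrun \cite{LeB21} showed that a closed Einstein metric with $\det W^+>0$ is conformally K\"ahler up to a double cover. Catino and Dameno \cite{CD26} recently proved that it suffices for $\l_3$ to be simple everywhere. In addition, Gursky and LeBrun \cite{GL99} proved that $\int|W^+|^2\geq\int\frac{S^2}{24}$ whenever $S>0$ and $W^+\not\equiv0$, with equality only for locally K\"ahler metrics.

Much less is known when $S<0$. Li and Zhang \cite{LZ22} proved that $\l_2\geq-\frac S{12}$ forces the metric to be K\"ahler up to a double cover. As they point out, this has the drawback of being a closed condition: K\"ahler metrics satisfy it with equality. Our main result needs only the sign of $\det W^+$, and only at points where $W^+$ is large.

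\begin{theorem}\label{thm main}
Let $(M^4,g)$ be a closed oriented Einstein four-manifold with $S<0$. Suppose that $\det W^+\leq0$ everywhere or, more generally, at every point where $\l_1<\frac S{12}$. Then
\begin{equation}\label{main ineq}
\int_M|W^+|^2\,dg\leq\int_M\frac{S^2}{24}\,dg .
\end{equation}
Equality holds if and only if $(M,g)$ or a double Riemannian cover is K\"ahler with the given orientation.
\end{theorem}

The hypothesis holds on a $C^2$-neighborhood of every negative K\"ahler-Einstein metric, and of every anti-self-dual Einstein metric with $S<0$. It also holds when $\Rm^+\leq0$. If $\l_2\geq-\frac S{12}$, then $|W^+|^2\geq\frac{S^2}{24}$ pointwise, so the negative case of the theorem of Li and Zhang is contained in the equality case of Theorem \ref{thm main}.

Writing $\chi$ and $\tau$ for the Euler characteristic and the signature, we obtain the following extension of the Miyaoka-Yau inequality \cite{Miy77,Yau77}.

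\begin{corollary}\label{cor MY}
Under the assumptions of Theorem \ref{thm main}, the following hold:
\begin{enumerate}
\item $\int_MS^2\,dg\geq32\pi^2(2\chi+3\tau)$, with equality if and only if $g$ is K\"ahler up to a double cover.
\item $\chi\geq3\tau$, with equality if and only if the universal cover is homothetic to the complex hyperbolic plane with its complex orientation.
\end{enumerate}
\end{corollary}

\begin{remark}
LeBrun \cite{LeB95} proved these conclusions for Einstein metrics on almost complex four-manifolds with a nonzero Seiberg-Witten invariant. Corollary \ref{cor MY} assumes nothing about the smooth structure. Some hypothesis is needed: a quintic surface in $\mathbb{CP}^3$ with reversed orientation has $\chi=55$ and $\tau=35$, so its Einstein metric violates both inequalities.
\end{remark}

Our second result shows that the symplectic structure of a K\"ahler-Einstein surface persists on an explicit open range of curvatures.

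\begin{theorem}\label{thm symp}
Let $(M^4,g)$ be a closed oriented Einstein four-manifold with $S<0$. If $\l_2\geq-\frac S{16}$ everywhere, then $M$ or a double cover carries a symplectic form $\Omega$, inducing the given orientation, whose canonical class $K$ satisfies $[\Omega]=2\pi K$. In particular, this manifold is a minimal symplectic four-manifold of general type.
\end{theorem}

No bound on $W^-$, the diameter, the volume or the injectivity radius is assumed. When $b^+>1$, the symplectic manifold has a nonzero Seiberg-Witten invariant by Taubes \cite{Tau94}, so it admits no metric of positive scalar curvature \cite{Wit94}.

Inequality \eqref{main ineq} does not really depend on the Einstein equation. It holds for metrics with harmonic self-dual Weyl tensor, whose scalar curvature need not be constant. Recall that $-\frac12\l_3\leq\l_2\leq\l_3$ always.

\begin{theorem}\label{thm harmonic}
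Let $(M^4,g)$ be a closed oriented four-manifold with $\delta W^+=0$.
\begin{enumerate}
\item If $\l_2\geq-\frac25\l_3$ everywhere, then \eqref{main ineq} holds. Equality holds if and only if either $W^+\equiv0$ and $S\equiv0$, or $S$ is a negative constant and $g$ is K\"ahler up to a double cover.
\item If $\l_1$ is simple everywhere, that is, $\l_2>-\frac12\l_3$, then the Yamabe constant of $[g]$ is negative and
\[
\int_M|W^+|^{5/3}\,dg\leq\int_M\Big(\frac{|S|}{\sqrt{24}}\Big)^{5/3}dg .
\]
Equality holds if and only if $g$ is K\"ahler up to a double cover.
\end{enumerate}
\end{theorem}

Part (2) is the counterpart, for the smallest eigenvalue, of the theorem of Catino and Dameno. Part (1) has a consequence for K\"ahler-Einstein surfaces. Let $H_{\min}$, $H_{\max}$ and $H_{\rm av}$ denote the minimum, maximum and average of the holomorphic sectional curvature at a point. The ratio $(H_{\rm av}-H_{\min})/(H_{\max}-H_{\min})$ lies in $[\frac13,\frac23]$. Upper bounds on it characterize ball quotients \cite{SY81,CD26}. We show that a lower bound controls the signature.

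\begin{corollary}\label{cor KE}
A closed K\"ahler-Einstein surface with $S<0$ and
\[
H_{\rm av}-H_{\min}\geq\tfrac38(H_{\max}-H_{\min})
\]
everywhere satisfies $c_1^2\geq2c_2$. Equality holds if and only if it is covered by a product of two hyperbolic planes.
\end{corollary}

\begin{remark}
These results stop short of a K\"ahler metric under the open conditions alone. We obtain K\"ahlerity only in the equality cases, and we make no claim that it holds otherwise. The constants $\frac1{16}$ and $\frac25$ come from the method, and we do not know the optimal ones.
\end{remark}

Let us describe the proofs. The idea of combining the Weitzenb\"ock formula for $W^+$ with the one for an eigenform is due to LeBrun \cite{LeB21}, and first-order relations of Derdzinski \cite{Der83} were added to it in \cite{CD26}. Those papers treat the largest eigenvalue and obtain a vanishing theorem. For the smallest eigenvalue the terms have competing signs. We keep all of them, and obtain a family of divergence identities depending on two arbitrary functions of $\l_1$. Suitable choices of these functions produce the integrand $|W^+|^2-\frac{S^2}{24}$ plus nonnegative terms. For Theorem \ref{thm symp} we use the curvature form of the canonical bundle of the eigenform. This is the pullback, by a section, of the closed form on the twistor space studied by Reznikov \cite{Rez93} and Fine and Panov \cite{FP09}. We prove that it is nondegenerate by a Bernstein-type estimate for $\nabla W^+$.

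Theorems \ref{thm main}, \ref{thm symp} and \ref{thm harmonic} are proved in Sections 2, 3 and 4, respectively.

\section{The Einstein Case}

We begin with two propositions that assume only $\delta W^+=0$; they will be used again in Section 4. From now on we write $W$ for $W^+$, and we set
\[
f=-\l_1,\qquad h=\l_3-\l_2 .
\]
Then $0\leq h\leq3f$ and
\begin{equation}\label{algebra}
\l_2=\tfrac12(f-h),\qquad\l_3=\tfrac12(f+h),\qquad|W|^2=\tfrac32f^2+\tfrac12h^2 .
\end{equation}
We identify vectors with one-forms and give $e^1\wedge e^2$ unit length. A form $\omega\in\Lambda^+$ with $|\omega|^2=2$ defines an almost complex structure $J$ by $\omega=g(J\cdot,\cdot)$.

On the open set $M_0=\{\l_1<\l_2\}$, the function $f$ is smooth and positive, and
\[
\mu=\frac h{3f}\in[0,1).
\]
On this set there is a smooth eigenform $\omega$ for $\l_1$ with $|\omega|^2=2$, defined locally up to sign. With $\dv\omega=\sum_i(\nabla_{e_i}\omega)(e_i,\cdot)$, put
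\[
\theta=-J\dv\omega,\qquad\sigma=\nabla\log f,\qquad\zeta=-\tfrac12\theta-\tfrac13\sigma .
\]
These do not depend on the sign of $\omega$, so they are smooth vector fields on $M_0$.

\begin{proposition}\label{prop 2.1}
Suppose that $\delta W=0$. At each point of $M_0$ there is a vector $\xi$ such that $\zeta=\mu\xi$, $|\nabla\omega|^2=|\theta|^2+4|\xi|^2$, and
\begin{align}
\dv\sigma&=\tfrac S2+3f-\tfrac{h^2}f-\tfrac13|\sigma|^2+6(1-\mu^2)|\xi|^2,\label{div sigma}\\
\dv\zeta&=\tfrac{h^2}{3f}-\tfrac23\langle\sigma,\zeta\rangle-(1-\mu^2)|\xi|^2 .\label{div zeta}
\end{align}
\end{proposition}

\begin{proposition}\label{prop 2.2}
Suppose that $\delta W=0$, and let $\alpha=\alpha(f)$ and $\beta=\beta(f)$ be smooth functions of $f$. Then on $M_0$,
\[
\dv(\alpha\sigma+\beta\zeta)=\alpha\big(\tfrac S2+3f\big)+(\beta-3\alpha)\tfrac{h^2}{3f}+Q,
\]
where
\[
Q=\big(f\alpha'-\tfrac13\alpha\big)|\sigma|^2+\big(f\beta'-\tfrac23\beta\big)\mu\langle\sigma,\xi\rangle+(6\alpha-\beta)(1-\mu^2)|\xi|^2 .
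\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop 2.1}]
At any point of $M$, choose orthogonal eigenforms $\omega_k$ for $\l_k$ with $|\omega_k|^2=2$, and fix their signs so that $J_1J_2=J_3$. Define vectors $T_{kl}$ by
\[
\langle T_{kl},v\rangle=\tfrac12\langle(\nabla_vW)\omega_k,\omega_l\rangle,
\]
and set $y_1=J_1T_{23}$, $y_2=J_2T_{31}$, $y_3=J_3T_{12}$. The equation $\delta W=0$ says that $\sum_kJ_kT_{kl}=0$ for each $l$. Applying $J_l$ gives Derdzinski's relations
\begin{equation}\label{Bianchi}
T_{11}=y_3-y_2,\qquad T_{22}=y_1-y_3,\qquad T_{33}=y_2-y_1 .
\end{equation}

Now let the point lie in $M_0$, take $\omega_1=\omega$, and write
\[
\nabla\omega=a\otimes\omega_2+b\otimes\omega_3,\qquad X=-J_3a,\qquad Y=J_2b,\qquad\xi=\tfrac12(Y-X).
\]
Since $\dv\omega=J_2a+J_3b$, we have $\theta=X+Y$. Hence
\[
|\nabla\omega|^2=2|X|^2+2|Y|^2=|\theta|^2+4|\xi|^2 .
\]
Differentiating $W\omega=\l_1\omega$ gives
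\[
T_{11}=-\nabla f,\qquad T_{12}=-(\l_2-\l_1)a,\qquad T_{13}=-(\l_3-\l_1)b,
\]
so that
\begin{equation}\label{y and X}
y_3=(\l_2-\l_1)X,\qquad y_2=-(\l_3-\l_1)Y .
\end{equation}
By \eqref{algebra}, the first relation in \eqref{Bianchi} becomes $-\nabla f=\frac32f\theta+h\xi$. This is the statement $\zeta=\mu\xi$, or equivalently
\begin{equation}\label{theta}
\theta=-\tfrac23\sigma-2\mu\xi .
\end{equation}

Next we use the Weitzenb\"ock formula for $\delta W=0$ (see \cite{Der83,LeB21}),
\begin{equation}\label{Weitz}
\Delta W=\tfrac S2W-6W^2+2|W|^2I .
\end{equation}
Taking the divergence of $\nabla\l_1=\frac12\langle(\nabla W)\omega,\omega\rangle$ yields
\[
\Delta\l_1=\tfrac12\langle(\Delta W)\omega,\omega\rangle+2\langle T_{12},a\rangle+2\langle T_{13},b\rangle .
\]
By \eqref{Weitz} and \eqref{algebra}, this reads
\begin{equation}\label{Lap f}
\Delta f=\tfrac S2f+3f^2-h^2+2(\l_2-\l_1)|X|^2+2(\l_3-\l_1)|Y|^2 .
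\end{equation}
In view of \eqref{theta}, the last two terms add up to
\[
f\big(\tfrac32|\theta|^2+6\mu\langle\theta,\xi\rangle+6|\xi|^2\big)=f\big(\tfrac23|\sigma|^2+6(1-\mu^2)|\xi|^2\big).
\]
Since $\dv\sigma=\Delta f/f-|\sigma|^2$, we obtain \eqref{div sigma}.

Finally, we pair $\omega$ with the Weitzenb\"ock formula for self-dual two-forms,
\[
(dd^*+d^*d)\omega=\nabla^*\nabla\omega-2W\omega+\tfrac S3\omega .
\]
Self-duality gives $\langle d^*d\omega,\omega\rangle=\langle dd^*\omega,\omega\rangle$. The Leibniz rule and $d^*\omega=-\dv\omega$ give $\langle dd^*\omega,\omega\rangle=|\theta|^2-\dv\theta$. As $|\omega|$ is constant, it follows that
\[
2|\theta|^2-2\dv\theta=|\nabla\omega|^2+4f+\tfrac23S .
\]
Therefore, using \eqref{theta} again,
\begin{align*}
\dv\theta&=-2f-\tfrac S3+\tfrac12|\theta|^2-2|\xi|^2\\
&=-2f-\tfrac S3+\tfrac29|\sigma|^2+\tfrac43\langle\sigma,\zeta\rangle-2(1-\mu^2)|\xi|^2 .
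\end{align*}
Substituting this and \eqref{div sigma} into $\dv\zeta=-\frac12\dv\theta-\frac13\dv\sigma$ proves \eqref{div zeta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop 2.2}]
Since $\nabla f=f\sigma$, we have
\[
\dv(\alpha\sigma+\beta\zeta)=\alpha\dv\sigma+\beta\dv\zeta+f\alpha'|\sigma|^2+f\beta'\langle\sigma,\zeta\rangle .
\]
It remains to insert \eqref{div sigma}, \eqref{div zeta} and $\zeta=\mu\xi$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm main}]
Scale $g$ so that $S=-12$. We must show that $\int_M(|W|^2-6)\,dg\leq0$. Let $U=\{f>1\}$. Since $h\leq3f$, we have
\begin{equation}\label{outside}
|W|^2\leq6f^2\leq6\quad\text{on }M\setminus U .
\end{equation}
On the closure of $U$ we have $\l_1\leq-1$ and, by assumption, $\l_2\geq0$. Thus $\overline U\subset M_0$, and on $\overline U$ we have $h\leq f$ and $\mu\leq\frac13$. If $U$ is nonempty, then at a maximum point of $f$ equation \eqref{Lap f} gives $0\geq3f^2-6f-h^2\geq2f^2-6f$. Hence $1<f\leq3$ on $U$.

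We apply Proposition \ref{prop 2.2} to $V=\alpha\sigma+\beta\zeta$ with
\[
\alpha=\tfrac1{12}(19f-14),\qquad\beta=\tfrac{19}2(f-1).
\]
Using \eqref{algebra}, we find
\begin{equation}\label{key}
\dv V=|W|^2-6+E+Q\quad\text{on }U,
\end{equation}
where
\begin{align*}
E&=\tfrac{13}4(f-2)^2+\tfrac{h^2}{12f}(13f-24),\\
Q&=\tfrac1{18}(19f+7)|\sigma|^2+\tfrac{19}6(f+2)\mu\langle\sigma,\xi\rangle+\tfrac52(1-\mu^2)|\xi|^2 .
\end{align*}

We claim that $E\geq0$, with equality only when $f=2$ and $h=0$. This is clear when $13f>24$. When $13f\leq24$, the bound $h\leq f$ gives
\[
E\geq\tfrac{13}4(f-2)^2+\tfrac f{12}(13f-24)=\tfrac13(13f^2-45f+39),
\]
which is positive because $45^2-4\cdot13\cdot39=-3$.

We also claim that $Q$ is positive definite in $(\sigma,\xi)$. Since $\mu\leq\frac13$, it suffices to check that
\[
361(f+2)^2<160(19f+7)\qquad\text{for }1\leq f\leq3 .
\]
At the endpoints this reads $3249<4160$ and $9025<10240$. It holds in between because the left side is convex and the right side is linear.

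Next we integrate \eqref{key}. Fix a smooth nondecreasing function $\eta$ that equals $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$, and let $\eta_\varepsilon(f)=\eta((f-1)/\varepsilon)$. The field $\eta_\varepsilon V$ extends by zero to a smooth field on $M$, so
\[
\int_U\eta_\varepsilon\dv V\,dg=-\int_U\eta_\varepsilon'\,\alpha f|\sigma|^2\,dg-\int_U\eta_\varepsilon'\,\beta f\langle\sigma,\zeta\rangle\,dg .
\]
The first term on the right is nonpositive, as $\alpha>0$ on $U$. In the second, $\eta_\varepsilon'\beta$ is bounded independently of $\varepsilon$, and $\sigma$ and $\zeta$ are bounded on $\overline U$. The integrand vanishes outside $\{1<f\leq1+\varepsilon\}$, whose volume tends to zero. Letting $\varepsilon\to0$, we get $\int_U\dv V\,dg\leq0$. Hence
\begin{equation}\label{deficit}
\int_M(6-|W|^2)\,dg\geq\int_U(E+Q)\,dg+\int_{M\setminus U}(6-|W|^2)\,dg\geq0 ,
\end{equation}
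which proves \eqref{main ineq}.

Suppose now that equality holds. Then $E=Q=0$ on $U$, and $|W|^2=6$ on $M\setminus U$. In particular $U=\{f=2\}$ is both open and closed.

If $U=M$, then $\sigma=\xi=0$. Thus $\theta=0$ by \eqref{theta}, and $\nabla\omega=0$ by Proposition \ref{prop 2.1}. The eigenforms of $\l_1$ with $|\omega|^2=2$ form a two-sheeted covering of $M$, and the tautological form on it is a K\"ahler form. So $M$ or a connected double cover is K\"ahler.

If $U$ is empty, then equality in \eqref{outside} shows that the eigenvalues are $(-1,-1,2)$ everywhere. Locally $W=\frac32\omega_3\otimes\omega_3-I$ with $\omega_3$ smooth, so $T_{11}=T_{22}=T_{33}=T_{12}=0$. By \eqref{Bianchi}, $y_1=y_2=y_3=0$, that is, $\nabla W=0$. But the right side of \eqref{Weitz} equals $-12W\neq0$, a contradiction.

Conversely, K\"ahler metrics satisfy $|W|^2=\frac{S^2}{24}$ pointwise.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor MY}]
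For an Einstein metric, the Gauss-Bonnet and signature formulas (see \cite{Bes87}) give
\begin{align*}
4\pi^2(2\chi+3\tau)&=\int_M\Big(\frac{S^2}{24}+2|W^+|^2\Big)dg,\\
8\pi^2(\chi-3\tau)&=\int_M\Big(\frac{S^2}{24}-|W^+|^2+3|W^-|^2\Big)dg .
\end{align*}
Both inequalities, and the equality case of (1), follow from Theorem \ref{thm main}. Equality holds in (2) exactly when $g$ is locally K\"ahler-Einstein with $W^-=0$. This means that its holomorphic sectional curvature is a negative constant.
\end{proof}

\section{The Symplectic Structure}

In this section $g$ is Einstein with $S=-12$, and we keep the notation from the proof of Proposition \ref{prop 2.1}. Put
\[
N=\sum_i\tr\big(W\circ\nabla_{e_i}W\circ\nabla_{e_i}W\big).
\]
The first proposition is the self-dual form of a Bochner formula of Catino and Mastrolia \cite{CM20}; we include a proof in our normalization. The second is the estimate we need.

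\begin{proposition}\label{prop 3.1}
We have $\frac12\Delta|\nabla W|^2=|\nabla^2W|^2-13|\nabla W|^2-20N$.
\end{proposition}

\begin{proposition}\label{prop 3.2}
If $M$ is closed and $\l_2\geq\frac34$ everywhere, then $|\nabla W|^2<100$ and $\langle X,Y\rangle<2$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop 3.1}]
In the sums below, $(k,l,m)$ runs over the cyclic permutations of $(1,2,3)$. By \eqref{Bianchi} and $\l_1+\l_2+\l_3=0$,
\begin{equation}\label{norms}
\begin{aligned}
|\nabla W|^2&=\sum\big(|T_{kk}|^2+2|y_k|^2\big)=\sum\big(4|y_k|^2-2\langle y_l,y_m\rangle\big),\\
N&=\sum\l_k\big(|T_{kk}|^2-|y_k|^2\big)=-2\sum\l_k\big(|y_k|^2+\langle y_l,y_m\rangle\big).
\end{aligned}
\end{equation}
Let $E_k$ be the endomorphism of $\Lambda^+$ with $E_k\omega_k=0$, $E_k\omega_l=\omega_m$ and $E_k\omega_m=-\omega_l$. The curvature of $\Lambda^+$ is
\begin{equation}\label{curv}
R(v,w)=-\sum\Rm(\omega_k)(v,w)\,E_k ,
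\end{equation}
and $\Rm(\omega_k)=(\l_k-1)\omega_k$. Since the Ricci tensor is $-3g$ and the curvature tensor is divergence free, commuting derivatives gives
\[
\Delta\nabla_iW=\nabla_i\Delta W-3\nabla_iW+2\sum_j[R(e_j,e_i),\nabla_jW].
\]

We pair this with $\nabla_iW$ and sum over $i$. By \eqref{Weitz}, the first two terms contribute $-9|\nabla W|^2-12N$. Viewing $T=(T_{pq})$ as a matrix of vectors, the last term contributes
\[
C=-2\sum_k(\l_k-1)\sum_{p,q}\big\langle J_k[E_k,T]_{pq},T_{pq}\big\rangle .
\]
The symmetric matrix $[E_1,T]$ has entries $0$, $-2T_{23}$, $2T_{23}$ on the diagonal, and entries $-T_{13}$, $T_{12}$, $T_{22}-T_{33}$ in the positions $12$, $13$, $23$. So for $k=1$ the inner sum is
\[
-4\langle y_1,T_{22}-T_{33}\rangle+4\langle J_1T_{12},T_{13}\rangle=-4\big(2|y_1|^2-\langle y_1,y_2+y_3\rangle+\langle y_2,y_3\rangle\big).
\]
Summing cyclically and using \eqref{norms}, we get $C=-4|\nabla W|^2-8N$. The formula follows.
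\end{proof}

\begin{proof}[Proof of Proposition \ref{prop 3.2}]
The assumption gives $M_0=M$ and
\[
f\geq\tfrac32,\qquad h\leq f-\tfrac32,\qquad\l_3-\l_1\geq\l_2-\l_1\geq\tfrac94 .
\]
At a maximum point of $f$, equation \eqref{Lap f} gives $3f^2-6f\leq(f-\frac32)^2$, so $f\leq\frac34(1+\sqrt3)<\frac{41}{20}$. Thus, everywhere on $M$,
\begin{equation}\label{range}
\tfrac32\leq f\leq\tfrac{41}{20},\qquad0\leq h\leq\tfrac{11}{20}.
\end{equation}

Set $u=y_3-y_2$, $v=y_2+y_3$ and $w=y_1-\frac14v$. Then \eqref{norms} and \eqref{algebra} give
\begin{align*}
|\nabla W|^2&=\tfrac52|u|^2+\tfrac54|v|^2+4|w|^2,\\
N&=f\big(2|w|^2-|u|^2-\tfrac18|v|^2\big)+h\big\langle u,w-\tfrac34v\big\rangle ,
\end{align*}
while \eqref{y and X} gives
\begin{equation}\label{XY bound}
(\l_2-\l_1)|X|^2+(\l_3-\l_1)|Y|^2\leq\tfrac49\big(|y_2|^2+|y_3|^2\big)=\tfrac29\big(|u|^2+|v|^2\big).
\end{equation}

We apply the maximum principle to the smooth function
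\[
G=|\nabla W|^2+45\big(|W|^2-3f\big).
\]
By \eqref{Weitz},
\[
\tfrac12\Delta|W|^2=|\nabla W|^2-6|W|^2-6\tr W^3,\qquad\tr W^3=-\tfrac34f(f^2-h^2).
\]
Combining this with Proposition \ref{prop 3.1}, \eqref{Lap f} and \eqref{XY bound}, we obtain
\[
\tfrac12\Delta G\geq B-45r,
\]
where
\begin{align*}
B&=32|\nabla W|^2-20N-30\big(|u|^2+|v|^2\big),\\
r&=\tfrac92f(f-1)(2-f)+\tfrac32(1+3f)h^2 .
\end{align*}
By \eqref{range},
\[
B-10|\nabla W|^2\geq55|u|^2+\tfrac54|v|^2+6|w|^2-11|u||w|-\tfrac{33}4|u||v|\geq0,
\]
where the last step uses $\frac{121}{24}+\frac{1089}{80}<55$. Since $(f-1)(2-f)\leq\frac14$, we also have
\[
r\leq\tfrac98\cdot\tfrac{41}{20}+\tfrac32\cdot\tfrac{143}{20}\cdot\big(\tfrac{11}{20}\big)^2<6 .
\]
Hence $|\nabla W|^2\leq27$ at a maximum point of $G$.

By \eqref{range} again, the function $|W|^2-3f=\frac32f(f-2)+\frac12h^2$ takes its values in $[-\frac98,\frac13]$. Therefore, everywhere on $M$,
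\[
|\nabla W|^2\leq27+45\big(\tfrac13+\tfrac98\big)<100 .
\]
In particular $|u|^2<40$, and \eqref{y and X} yields
\[
\langle X,Y\rangle=\frac{|u|^2-|v|^2}{4(\l_2-\l_1)(\l_3-\l_1)}<\frac{160}{81}<2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm symp}]
With $S=-12$, the hypothesis is $\l_2\geq\frac34$. After passing to a double cover if necessary, we may assume that $\omega$ is globally defined. Complete $\omega_1=\omega$ to a smooth local orthogonal frame of $\Lambda^+$ with $|\omega_k|^2=2$ and $J_1J_2=J_3$, not necessarily an eigenframe. There are one-forms $a,b,c$ with
\begin{align*}
\nabla\omega_1&=a\otimes\omega_2+b\otimes\omega_3,\\
\nabla\omega_2&=-a\otimes\omega_1+c\otimes\omega_3,\\
\nabla\omega_3&=-b\otimes\omega_1-c\otimes\omega_2 .
\end{align*}
The form $\omega_2+i\omega_3$ spans the canonical bundle of $J$, and the connection induced on this bundle has connection form $-ic$. Hence $\Omega=dc$ is a globally defined closed two-form representing $-2\pi c_1(M,J)$.

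The $\omega_3$-component of $R(\cdot,\cdot)\omega_2$ is $dc+a\wedge b$. By \eqref{curv}, which holds in any such frame, it also equals $-\Rm(\omega)=(f+1)\omega$. So
\[
\Omega=(f+1)\omega-a\wedge b .
\]
The form $a\wedge b$ is unchanged when $\omega_2,\omega_3$ are rotated, so we may evaluate it in an eigenframe. There
\[
\langle\omega,a\wedge b\rangle=\langle J_1a,b\rangle=-\langle J_3a,J_2b\rangle=\langle X,Y\rangle .
\]

For $t\in[0,1]$, let $\Omega_t=(f+1)\omega-t\,a\wedge b$. Since $f+1\geq\frac52$, Proposition \ref{prop 3.2} gives
\[
\Omega_t\wedge\Omega_t=2(f+1)\big(f+1-t\langle X,Y\rangle\big)\,dg>0 .
\]
Thus $\Omega=\Omega_1$ is symplectic and induces the given orientation. It is also homotopic to $\omega$ through nondegenerate forms, so its canonical class is $K=-c_1(M,J)=\frac1{2\pi}[\Omega]$.

It follows that $K^2>0$ and $K\cdot[\Omega]>0$. A symplectic sphere of self-intersection $-1$ would pair to $-1$ with $K$ by adjunction, whereas its area is positive. So there is no such sphere, and the manifold is minimal of general type.
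\end{proof}

\section{The Harmonic Self-Dual Weyl Case}

When $S$ is not constant, we can no longer normalize it or bound $f$ as in Section 2. Instead we apply Proposition \ref{prop 2.2} with functions $\alpha$ and $\beta$ that are homogeneous in $f$. This gives exact formulas.

\begin{proposition}\label{prop 4.1}
Let $(M^4,g)$ be closed and oriented with $\delta W=0$ and $\l_2\geq-\frac25\l_3$. Then $M_0=\{W\neq0\}$, the expression
\[
Q=f\big(\tfrac23|\sigma|^2+\tfrac32\mu\langle\sigma,\xi\rangle+\tfrac32(1-\mu^2)|\xi|^2\big)
\]
is positive definite in $(\sigma,\xi)$ on $M_0$, and
\[
\int_M\Big(\frac{S^2}{24}-|W|^2\Big)dg=\frac32\int_M\Big(f+\frac S6\Big)^2dg+\int_{M_0}Q\,dg .
\]
\end{proposition}

\begin{proof}
By \eqref{algebra}, the hypothesis means $3h\leq7f$. Hence $M_0=\{f>0\}=\{W\neq0\}$, and $\mu\leq\frac79$ on this set. The form $Q$ is positive definite when $\frac94\mu^2<4(1-\mu^2)$, that is, when $\mu<\frac45$. This proves the first two assertions.

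Proposition \ref{prop 2.2} with $\alpha=f$ and $\beta=\frac92f$ shows that $V=f\sigma+\frac92f\zeta$ satisfies
\begin{equation}\label{key2}
\dv V=|W|^2-\frac{S^2}{24}+\frac32\Big(f+\frac S6\Big)^2+Q\quad\text{on }M_0 .
\end{equation}

To integrate this we must deal with the zeros of $W$. Let $\eta$ be as in Section 2, and set $\eta_\varepsilon=\eta(f/\varepsilon)$ and $e=f(|\sigma|^2+|\xi|^2)$. By \eqref{div sigma}, there are constants $c_0,C_0>0$ with $\Delta f\geq c_0e-C_0$ on $M_0$. Since $\eta$ is nondecreasing, integration by parts gives $\int_{M_0}\eta_\varepsilon\Delta f\,dg\leq0$. Letting $\varepsilon\to0$, we conclude that $e\in L^1(M_0)$.

Now $\langle\nabla\eta_\varepsilon,V\rangle$ vanishes outside $\{0<f\leq\varepsilon\}$, and on this set it is bounded by a fixed multiple of $e$. Its integral therefore tends to zero. By \eqref{key2}, $\dv V$ is integrable, so dominated convergence gives $\int_{M_0}\dv V\,dg=0$. Finally, the first three terms on the right of \eqref{key2} add up to zero wherever $W=0$, so they may be integrated over all of $M$.
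\end{proof}

\begin{proof}[Proof of Theorem \ref{thm harmonic}]
(1) The inequality follows from Proposition \ref{prop 4.1}. If equality holds, then $f=-\frac S6$ on $M$, and $\sigma=\xi=0$ on $M_0$. The continuous function $f$ is thus locally constant on $\{f>0\}$, hence constant on $M$. If $f=0$, then $W\equiv0$ and $S\equiv0$. If $f>0$, then $S$ is a negative constant and $\nabla\omega=0$, so $g$ is K\"ahler up to a double cover, as in Section 2. The converse is immediate.

(2) Here $M_0=M$. Take $\alpha=2f^{2/3}$ and $\beta=12f^{2/3}$ in Proposition \ref{prop 2.2}. Then $Q=\frac23f^{2/3}|\sigma|^2$. Writing $\varphi=f^{1/3}$ and using \eqref{algebra}, we obtain after integration
\begin{equation}\label{Yamabe}
\int_M\big(6|\nabla\varphi|^2+S\varphi^2\big)\,dg=-4\int_M\frac{|W|^2}{\varphi}\,dg .
\end{equation}
The left side is the total scalar curvature of $\varphi^2g$, so the Yamabe constant is negative.

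Since $f\leq\sqrt{2/3}\,|W|$, with equality exactly when $h=0$, equation \eqref{Yamabe} implies
\[
\int_M|W|^{5/3}\,dg\leq\int_M\frac{|S|}{\sqrt{24}}\,|W|^{2/3}\,dg .
\]
H\"older's inequality now gives the stated estimate. If equality holds, then $\nabla\varphi=0$ and $h=0$, so $\sigma=\zeta=\theta=0$. Equation \eqref{div zeta} then gives $\xi=0$, and hence $\nabla\omega=0$. Conversely, K\"ahler metrics satisfy $|W|=|S|/\sqrt{24}$ pointwise.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor KE}]
Let $\omega_0$ be the K\"ahler form. The area forms of the complex lines at a point are $\frac12\omega_0+\frac1{\sqrt2}\psi$, where $\psi$ runs over the unit sphere of $\Lambda^-$. The corresponding holomorphic sectional curvature is $\frac S6+\frac12\langle W^-\psi,\psi\rangle$. If $f$ and $h$ are formed from the eigenvalues of $W^-$, then
\[
H_{\rm av}-H_{\min}=\tfrac12f,\qquad H_{\max}-H_{\min}=\tfrac14(3f+h).
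\]
The hypothesis is therefore $3h\leq7f$, and Theorem \ref{thm harmonic}(1) applies with the orientation reversed. It gives
\[
\int_M|W^-|^2\,dg\leq\int_M\frac{S^2}{24}\,dg=\int_M|W^+|^2\,dg ,
\]
so $c_1^2-2c_2=3\tau\geq0$.

If equality holds, the universal cover has parallel complex structures of both orientations. They commute, and their product is a parallel involution that splits the cover as a product of two surfaces. Both factors are hyperbolic because $g$ is Einstein with $S<0$. Conversely, such a product has $|W^+|=|W^-|$, and so $\tau=0$.
\end{proof}

\begin{thebibliography}{Wit94}

\bibitem[Bes87]{Bes87} A.~L. Besse, \emph{Einstein Manifolds}, Springer-Verlag, Berlin, 1987.

\bibitem[CD26]{CD26} G.~Catino and D.~Dameno, \emph{Conformal K\"ahler rigidity of Einstein four-manifolds}, arXiv:2607.21538, 2026.

\bibitem[CM20]{CM20} G.~Catino and P.~Mastrolia, \emph{Bochner-type formulas for the Weyl tensor on four-dimensional Einstein manifolds}, Int. Math. Res. Not. IMRN (2020), 3794--3823.

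\bibitem[Der83]{Der83} A.~Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983), 405--433.

\bibitem[FP09]{FP09} J.~Fine and D.~Panov, \emph{Symplectic Calabi-Yau manifolds, minimal surfaces and the hyperbolic geometry of the conifold transition}, J. Differential Geom. 82 (2009), 155--205.

\bibitem[GL99]{GL99} M.~J. Gursky and C.~LeBrun, \emph{On Einstein manifolds of positive sectional curvature}, Ann. Global Anal. Geom. 17 (1999), 315--328.

\bibitem[LeB95]{LeB95} C.~LeBrun, \emph{Einstein metrics and Mostow rigidity}, Math. Res. Lett. 2 (1995), 1--8.

\bibitem[LeB21]{LeB21} C.~LeBrun, \emph{Einstein manifolds, self-dual Weyl curvature, and conformally K\"ahler geometry}, Math. Res. Lett. 28 (2021), 127--144.

\bibitem[LZ22]{LZ22} X.~Li and Y.~Zhang, \emph{K\"ahlerity of Einstein four-manifolds}, arXiv:2206.04870, 2022.

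\bibitem[Miy77]{Miy77} Y.~Miyaoka, \emph{On the Chern numbers of surfaces of general type}, Invent. Math. 42 (1977), 225--237.

\bibitem[Rez93]{Rez93} A.~G. Reznikov, \emph{Symplectic twistor spaces}, Ann. Global Anal. Geom. 11 (1993), 109--118.

\bibitem[SY81]{SY81} Y.-T. Siu and P.~Yang, \emph{Compact K\"ahler-Einstein surfaces of nonpositive bisectional curvature}, Invent. Math. 64 (1981), 471--487.

\bibitem[Tau94]{Tau94} C.~H. Taubes, \emph{The Seiberg-Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

\bibitem[Wit94]{Wit94} E.~Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994), 769--796.

\bibitem[Wu21]{Wu21} P.~Wu,\emph{Einstein four-manifolds with self-dual Weyl curvature of nonnegative determinant}, Int. Math. Res. Not. IMRN (2021), 1043--1054.

\bibitem[Yau77]{Yau77} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. 74 (1977), 1798--1799.

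\end{thebibliography}

\end{document}
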